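# The $MM^*$ estimate for symmetric convex bodies: $\sqrt{\log n}$ up to an iterated logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every origin-symmetric convex body in $\mathbb R^n$ has a position in which $M(K)M^*(K)\le C\sqrt{\log n\,\log\log n}$. The best previous bound was Pisier's $C\log n$, from 1980. The cube shows that $\sqrt{\log n}$ is necessary, and this order is conjectured to be the truth. Our bound determines the exponent of the logarithm and proves the conjecture up to a factor $\sqrt{\log\log n}$.

## 1. Introduction

For a convex body $K\subset\mathbb R^n$ with the origin in its interior, put
$$M(K)=\int_{S^{n-1}}\|x\|_K\,d\sigma(x),\qquad M^*(K)=M(K^\circ),$$
where $\sigma$ is the uniform probability measure. Throughout, $c$ and $C$ denote positive absolute constants.

### Previous results

The theorem of Figiel and Tomczak-Jaegermann [FT], combined with Pisier's bound on the $K$-convexity constant [P1, P2], gives for symmetric $K$
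$$\inf_{T\in GL_n}M(TK)M^*(TK)\le C\log(1+d_K)\le C\log (1+n). \tag{1}$$
Here $d_K\le\sqrt n$ is the Banach–Mazur distance from $K$ to the Euclidean ball. This estimate and its method underlie Milman's reverse Brunn–Minkowski inequality, Pisier's regular $M$-ellipsoids [P2], and their extension to $p$-convex bodies by Bastero, Bernués and Peña [BBP].

It is a well-known conjecture that $\log n$ in (1) can be replaced by $\sqrt{\log n}$; see [AGM, §6.8], [AS, p. 207], and the recent discussions in [Bi, PP]. The following was known.

* The cube requires $c\sqrt{\log n}$. Pisier proved the conjecture for unconditional bodies (see [PP]).
* The $K$-convexity constant can have order $\log n$ (Bourgain [Bo]), so the classical proof of (1) gives nothing better.
* Paouris and Pathak [PP] and Bizeul [Bi], following Bizeul and Klartag [BK], proved in 2026 the optimal bound $C\sqrt{\log n}$ for each of $M$ and $M^*$ under volume normalization. For the product this again gives $C\log n$, now without symmetry.
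* The order $\log n$ is sharp for the simplex [BLPS]. It is also sharp for symmetric bodies in isotropic position [Bi].

To my knowledge, no bound $o(\log n)$ was known for general symmetric bodies.

### New results

We say that $K$ is in *$\ell$-position* if $M(K)\le M(TK)$ for all $T\in SL_n$. By compactness, every symmetric convex body has such a position.

**Theorem 1.** *Let $K\subset\mathbb R^n$ be an origin-symmetric convex body in $\ell$-position, and let $L=\max\{3,\log d_K\}$. Then*
$$M(K)M^*(K)\le C\sqrt{L\log L}.$$
*In particular, $M(K)M^*(K)\le C\sqrt{\log n\,\log\log n}$ for $n\ge3$.*

Thus the extremal order is $(\log n)^{1/2+o(1)}$ for symmetric bodies, whereas it is $\log n$ for general bodies. I do not know how to remove the factor $\sqrt{\log\log n}$, so the exact form of the conjecture remains open.

Theorem 1 follows from a dimension-free inequality that needs no convexity. Let $G$ be a standard Gaussian vector in $\mathbb R^n$. We set the gradient of a Lipschitz function to $0$ where it does not exist.

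**Theorem 2.** *Let $h,g:\mathbb R^n\to\mathbb R$ be Lipschitz, let $\Lambda\in GL_n(\mathbb R)$, and let $L\ge3$. Suppose that for all $x,y$,*
$$|\nabla h(x)\cdot\nabla g(y)|\le1,\qquad |\Lambda^{T}\nabla h(x)|\le1,\qquad|\Lambda^{-1}\nabla g(y)|\le e^L .$$
*Then*
$$\Big|\operatorname{tr}\big(\mathbb E[\nabla h(G)G^T]\;\mathbb E[\nabla g(G)G^T]\big)\Big|\le C\sqrt{L\log L}.$$

The regular ellipsoids of [P2] and [BBP, Lemma 3] have entropy numbers $O_\alpha((n/k)^\alpha)$, where $\alpha>1/2$ in the convex case. Theorem 1 nearly determines the best constant at the endpoint $\alpha=1/2$. Write $N(A,B)$ for the least number of translates of $B$ that cover $A$.

**Corollary 3.** *Let $\lambda_n$ be the infimum of all $\lambda\ge1$ with the following property: every symmetric convex body $K\subset\mathbb R^n$ admits a centred ellipsoid $E$ such that*
$$\max\{N(K,tE),\,N(E,tK),\,N(K^\circ,tE^\circ),\,N(E^\circ,tK^\circ)\}\le e^{\lambda n/t^2}\quad\text{for all }t>0.$$
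*Then $c\sqrt{\log n}\le\lambda_n\le C\sqrt{\log n\,\log\log n}$ for $n\ge3$.*

Both (1) and [PP] give $\lambda_n\le C\log n$. Unlike in [PP], the volume of $E$ is not prescribed here.

### The method

Pisier's proof of (1) continues the noise operator analytically to distance $1/L$ from the real axis. We continue it to distance about $1/\sqrt L$ by passing from gradients to Hessians.

Rotating the Gaussian noise shows that the Hessians are controlled by a norm invariant under *left* multiplication by unitaries. Hessians are symmetric, so they are also controlled by a norm invariant under *right* multiplication. The main new fact is Proposition 7: complex interpolation between a left-invariant and a right-invariant convex function, with a fraction $\theta$ of a Hilbert norm, gives an analyticity angle $c\sqrt\theta$. For general norms the angle is only $c\theta$.

The interpolation construction is modelled on [CCRSW]. The passage from a sector condition to semigroup contractivity is the classical Lumer–Phillips computation; see [CD] for a modern account in $L_p$. Step 1 of Section 6 is Pisier's argument.

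## 2. Preliminaries

Let $\mathbb M$ be the space of complex $n\times n$ matrices, with $\langle X,Y\rangle=\operatorname{tr}(Y^*X)$, Hilbert–Schmidt norm $|X|$ and trace norm $\|X\|_1$. Gradients and Hessians on $\mathbb M$ refer to the real inner product $\operatorname{Re}\langle\cdot,\cdot\rangle$. A function $\varphi$ on $\mathbb M$ is *left-invariant* if $\varphi(UX)=\varphi(X)$ for all unitary $U$. *Right-invariant* is defined analogously.

The unit circle $\mathbb T$ carries normalized length, and $\int$ without a domain or differential means integration over $\mathbb T$. Its right and left halves are $\mathbb T_+$ and $\mathbb T_-$. Elements of the Hardy spaces $H^p$ are identified with their boundary values, so $F(0)=\int F$ for $p\ge1$.

We use the following factorization theorem.

**Wiener–Masani theorem [WM].** *If $W:\mathbb T\to\mathbb M$ is measurable and $\varepsilon I\preceq W\preceq\varepsilon^{-1}I$, then $W=u^*u$ a.e. for some $u$ with $u,u^{-1}\in H^\infty(\mathbb M)$.*

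By transposition there is also such a factorization $W=vv^*$. The scalar case is the existence of an outer function with prescribed modulus.

For $|z|\le1$, let $P_z$ be the operator on Gaussian $L^2$ that multiplies the Hermite chaos of degree $k$ by $z^k$. It acts entrywise on vectors and matrices. It is an $L^2$ contraction and depends holomorphically on $z$ for $|z|<1$. For real $z$,
$$P_zf(x)=\mathbb Ef(zx+\sqrt{1-z^2}\,G).$$

**Lemma 4.** *Let $\psi$ be holomorphic on $\{|z|<r\}$ with $|\psi|\le e^{b}$, where $b\ge1$. If $|\psi|\le1$ on $(-r,r)$, then $|\psi'(0)|\le Cb/r$.*

*Proof.* We may take $r=1$. The two-constants theorem in each half-disc gives $\log|\psi(z)|\le Cb\,|\operatorname{Im}z|$ for $|z|\le1/2$. Apply Cauchy's estimate on the circle $|z|=1/(2b)$. ∎

## 3. Two scalar lemmas

In the next lemma it is essential that $m$ does not depend on $a$.

**Lemma 5.** *There is a real function $m\in L^\infty(\mathbb T)$ such that, for all $a\in(0,1]$ and $f,g\in H^1$,*
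$$\Big|\int\operatorname{Im}(f+g)-\int m\operatorname{Re}(f+g)\Big|\le C\int_{\mathbb T_+}|g-a\bar f|+C\int_{\mathbb T_-}|f-a\bar g| .$$

*Proof.* Identify the disc conformally with the strip $|\operatorname{Re}z|<1$, so that $0$ corresponds to $0$ and $\mathbb T_\pm$ to the lines $\operatorname{Re}z=\pm1$. Fix a real odd function $\beta\in C_c^\infty(-1,1)$ with $\int\beta(\omega)e^{-\omega}d\omega=-1$. Define
$$m_0(y)=i\int\beta(\omega)e^{i\omega y}\,d\omega,\qquad m(\pm1+iy)=\pm m_0(y).$$
The function $m_0$ is real and bounded. Put $\omega_0=\frac12\log a$ and
$$\mu(z)=-ie^{\omega_0z}+i(1+a)\int\beta(\omega)\frac{e^{\omega z}-e^{\omega_0z}}{e^\omega-ae^{-\omega}}\,d\omega. \tag{2}$$
The denominator equals $2e^{\omega_0}\sinh(\omega-\omega_0)$, so the singularity is removable. The function $\mu$ is entire, and
$$\mu(0)=-i,\qquad \mu(1+iy)-a\mu(-1+iy)=(1+a)m_0(y).\tag{3}$$

We claim that $|\mu|\le C$ on the closed strip, uniformly in $a$.

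Suppose first that $\omega_0\in[-2,0]$. The function $k(\omega)=\beta(\omega)(\omega-\omega_0)/(e^\omega-ae^{-\omega})$ has uniformly bounded $C^2$ norm. The integral in (2) equals
$$\int_0^z e^{\omega_0(z-\zeta)}\Big(\int k(\omega)e^{\omega\zeta}\,d\omega\Big)d\zeta .$$
Two integrations by parts show that the inner integral is $O((1+|\zeta|)^{-2})$ on the strip. This proves the claim in this case.

Suppose next that $\omega_0<-2$. Then the denominator is at least $e^{-1}-e^{-3}$ on the support of $\beta$, so the part of (2) containing $e^{\omega z}$ is bounded. The remaining part is
$$-ie^{\omega_0z}\Big(1+(1+a)\int\frac{\beta(\omega)\,d\omega}{e^\omega-ae^{-\omega}}\Big).$$
The bracket is $O(a)$ by the normalization of $\beta$, and $|e^{\omega_0z}|\le a^{-1/2}$. The claim follows.

Now put $\nu(z)=-\overline{\mu(-\bar z)}$. This function is bounded and holomorphic on the strip, and $\nu(0)=-i$. Hence
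$$\int\operatorname{Re}(\mu f+\nu g)=\int\operatorname{Im}(f+g).$$
By (3), $\mu-m=-a(\bar\nu-m)$ on $\mathbb T_+$, and $\nu-m=-a(\bar\mu-m)$ on $\mathbb T_-$. Therefore
$$\operatorname{Re}(\mu f+\nu g)-m\operatorname{Re}(f+g)=\begin{cases}\operatorname{Re}\big((\nu-m)(g-a\bar f)\big)&\text{on }\mathbb T_+,\\ \operatorname{Re}\big((\mu-m)(f-a\bar g)\big)&\text{on }\mathbb T_-.\end{cases}$$
Integrating gives the lemma. ∎

From now on, $\theta\in(0,1/2]$ and $J\subset\mathbb T_+$ is an arc of measure $\theta$.

**Lemma 6.** *Let $\tau\in(0,1]$. Suppose that $p_1,q_1,p_2,q_2\in H^2$ and $\rho\in L^2(\mathbb T)$ satisfy*
$$\begin{aligned}\bar q_1-\tau p_1&=q_2-\tau\bar p_2=\rho&&\text{on }\mathbb T_+,\\ p_1-\tau\bar q_1&=\bar p_2-\tau q_2=\rho&&\text{on }\mathbb T_-,\end{aligned}$$
*and that $p_2=\bar p_1$ and $q_2=\bar q_1$ on $J$. Put $\mathcal E=\int|\rho|^2+\int_J(|p_1|^2+|q_1|^2)$. Then*
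$$\Big|\int\operatorname{Im}(p_1p_2+q_1q_2)-\int m\operatorname{Re}(p_1p_2+q_1q_2)\Big|\le C\theta^{-1/2}\mathcal E .$$

*Proof.* Let $w$ be outer with $|w|=\tau^{\pm1/2}$ on $\mathbb T_\pm$. Fix $j\in\{1,2\}$ and put $p=wp_j$, $q=q_j/w$. Then
$$|\bar q-p|=\tau^{-1/2}|\rho|\quad\text{on all of }\mathbb T.$$
Considering the positive Fourier coefficients, we get $\|p-p(0)\|_2^2\le\mathcal E/\tau$. Also $\int_J|p|^2\le\mathcal E/\tau$, so $\theta|p(0)|^2\le4\mathcal E/\tau$. It follows that $\|p\|_2^2+\|q\|_2^2\le C\mathcal E/(\tau\theta)$. In particular,
$$\tau^2\int_{\mathbb T_+}|p_j|^2+\tau^2\int_{\mathbb T_-}|q_j|^2\le C\mathcal E/\theta.\tag{4}$$

Let $f=p_1p_2$ and $g=q_1q_2$. On $\mathbb T_+$ we have $g=(\tau\bar p_1+\bar\rho)(\tau\bar p_2+\rho)$, so
$$|g-\tau^2\bar f|\le\tau(|p_1|+|p_2|)|\rho|+|\rho|^2 .$$
Similarly, on $\mathbb T_-$,
$$|f-\tau^2\bar g|\le\tau(|q_1|+|q_2|)|\rho|+|\rho|^2.$$
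By (4) and the Cauchy–Schwarz inequality, each right-hand side has integral at most $C\theta^{-1/2}\mathcal E$ over its half-circle. Apply Lemma 5 with $a=\tau^2$. ∎

## 4. Interpolating left and right invariance

Let $\varphi:\mathbb M\to\mathbb R$ be smooth and left-invariant, with $\varepsilon\,\mathrm{Id}\preceq\nabla^2\varphi\preceq\varepsilon^{-1}\mathrm{Id}$ for some $\varepsilon>0$. Let $\Lambda$ be an invertible matrix. For $t\in\mathbb T$ define
$$\varphi_t(X)=\begin{cases}\tfrac12|X\Lambda|^2,&t\in J,\\ \varphi(X),&t\in\mathbb T_+\setminus J,\\ \varphi(X^*),&t\in\mathbb T_-.\end{cases}$$
Thus $\varphi_t$ is left-invariant on $\mathbb T_+$ and right-invariant on $\mathbb T_-$. Put
$$\Phi(T)=\inf\Big\{\int_{\mathbb T}\varphi_t(F(t))\,dt:\ F\in H^2(\mathbb M),\ F(0)=T\Big\}.\tag{5}$$

**Proposition 7.** *The function $\Phi$ is convex and has a Lipschitz gradient. For all $T,T'\in\mathbb M$, the number $\langle T-T',\nabla\Phi(T)-\nabla\Phi(T')\rangle$ lies in the sector*
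$$\Sigma_\theta=\{w\in\mathbb C:\ |\operatorname{Im}w|\le C_0\theta^{-1/2}\operatorname{Re}w\}.$$
*Here $C_0$ is absolute. In particular, it does not depend on $n$, $\varphi$, $\varepsilon$ or $\Lambda$.*

*Proof.* Decrease $\varepsilon$ so that the Hessian bounds hold for every $\varphi_t$.

**Step 1: minimizers and their derivatives.** By strong convexity, (5) has a unique minimizer $F_T$. Put $S_T(t)=\nabla\varphi_t(F_T(t))$. The Euler–Lagrange equation says that $S_T$ is orthogonal to all $F\in H^2(\mathbb M)$ with $F(0)=0$. Equivalently, $S_T^*\in H^2(\mathbb M)$. Hence
$$\int\langle F,S_T\rangle=\Big\langle F(0),\int S_T\Big\rangle\qquad(F\in H^2(\mathbb M)).\tag{6}$$
It follows that
$$\varepsilon\|F_T-F_{T'}\|_2^2\le\operatorname{Re}\int\langle F_T-F_{T'},S_T-S_{T'}\rangle\le\varepsilon^{-1}|T-T'|\,\|F_T-F_{T'}\|_2 .$$
So $T\mapsto F_T$ and $T\mapsto S_T$ are Lipschitz maps into $L^2$. By convexity of $\varphi_t$ and (6), $\int S_T$ is a subgradient of $\Phi$ at $T$. Thus $\Phi$ is convex, with Lipschitz gradient $\nabla\Phi(T)=\int S_T$.

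By continuity, it suffices to prove the sector condition when $T$ is invertible. Almost every point of the segment $[T,T']$ is then invertible. A Lipschitz curve in a Hilbert space is differentiable almost everywhere, so at almost every point of the segment the minimizer is differentiable in the direction $T'-T$.

Fix a point with both properties. Write $F,S$ for the corresponding functions, and $\xi,\eta$ for their derivatives in that direction. By dominated convergence,
$$\eta(t)=\nabla^2\varphi_t(F(t))\,\xi(t).$$
Moreover $\xi,\eta^*\in H^2(\mathbb M)$ and $\xi(0)=T'-T$, so $\int\langle\xi,\eta\rangle=\langle T'-T,\int\eta\rangle$. Since $\Sigma_\theta$ is a closed convex cone, integration along the segment reduces the proposition to the claim
$$\int\langle\xi,\eta\rangle\in\Sigma_\theta.\tag{7}$$

**Step 2: an analytic change of frame makes the minimizer constant.** First we show that if $\chi$ is convex, differentiable and left-invariant, then
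$$X\,\nabla\chi(X)^*\succeq0.\tag{8}$$
If $W+W^*\preceq0$, then $e^{sW}$ is a contraction for $s\ge0$, and hence an average of unitaries. Thus $\chi(e^{sW}X)\le\chi(X)$, which gives $\operatorname{Re}\operatorname{tr}(WX\nabla\chi(X)^*)\le0$. Taking $W$ skew-Hermitian shows that the matrix in (8) is Hermitian. Taking $W\preceq0$ then proves (8).

For $t\in\mathbb T_+$, apply (8) to $\varphi_t-\frac\varepsilon2|\cdot|^2$ and to $\frac1{2\varepsilon}|\cdot|^2-\varphi_t$. We obtain
$$\varepsilon FF^*\preceq FS^*\preceq\varepsilon^{-1}FF^*.$$
The function $\det F$ belongs to $H^{2/n}$ and is nonzero at $0$, so $F(t)$ is invertible a.e. Therefore $S=F\Delta$ on $\mathbb T_+$, where $\varepsilon I\preceq\Delta\preceq\varepsilon^{-1}I$. Taking adjoints in the same argument gives $S=\Delta F$ on $\mathbb T_-$, with the same bounds on $\Delta$.

By the Wiener–Masani theorem there are $u,v$ with $u^{\pm1},v^{\pm1}\in H^\infty(\mathbb M)$ such that
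$$u^*u=I,\quad vv^*=\Delta\quad\text{on }\mathbb T_+,\qquad\qquad u^*u=\Delta,\quad vv^*=I\quad\text{on }\mathbb T_-.$$
Then $S=u^*uFvv^*$ on all of $\mathbb T$. The function $D=uFv$ lies in $H^2(\mathbb M)$, and so does its adjoint $D^*=v^{-1}S^*u^{-1}$. Hence $D$ is a constant invertible matrix. Multiplying $u$ on the left and $v$ on the right by constant unitaries, we may assume that
$$D=\operatorname{diag}(s_1,\dots,s_n),\qquad s_1\ge\dots\ge s_n>0.$$

Put $\chi_t(Y)=\varphi_t(u(t)^{-1}Yv(t)^{-1})$. Replace $\xi$ by $u\xi v$ and $\eta$ by $(u^*)^{-1}\eta\,(v^*)^{-1}$. This leaves $\langle\xi,\eta\rangle$ unchanged, and now
$$\xi,\eta^*\in H^2(\mathbb M),\qquad\nabla\chi_t(D)=D,\qquad\eta=\nabla^2\chi_t(D)\,\xi .$$
Since $u$ is unitary on $\mathbb T_+$, the function $\chi_t$ is left-invariant there. Likewise, it is right-invariant on $\mathbb T_-$. On $J$ we have $vv^*=\Lambda\Lambda^*$, so $\chi_t(Y)=\frac12|Y|^2$.

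**Step 3: the constraints imposed by invariance.** Define real subspaces of $\mathbb M$ by
$$V_t=\begin{cases}\mathbb M,&t\in J,\\ \{WD:W^*=-W\},&t\in\mathbb T_+\setminus J,\\ \{DW:W^*=-W\},&t\in\mathbb T_-.\end{cases}$$
The Hessian $\nabla^2\chi_t(D)$ is the identity on $V_t$. On $J$ this is clear. On $\mathbb T_+\setminus J$ it follows by differentiating $\nabla\chi_t(e^{sW}D)=e^{sW}D$ at $s=0$. The case of $\mathbb T_-$ is symmetric.

The Hessian is also self-adjoint and positive semidefinite. Writing $\Pi_t$ for the orthogonal projection onto $V_t$, we conclude that
$$\Pi_t\eta=\Pi_t\xi,\qquad\operatorname{Re}\langle\xi,\eta\rangle\ge|\Pi_t\xi|^2\qquad\text{a.e. on }\mathbb T.\tag{9}$$

For $i\le j$, put
$$\tau=s_j/s_i,\qquad p_1=\xi_{ij},\quad q_1=\xi_{ji},\quad p_2=\overline{\eta_{ij}},\quad q_2=\overline{\eta_{ji}}.$$
These four functions belong to $H^2$. The space $V_t$ splits orthogonally over the pairs $i\le j$.

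Suppose that $i<j$. The entries of $WD$ in positions $(i,j)$ and $(j,i)$ range over the pairs $(\tau w,-\bar w)$ with $w\in\mathbb C$. The projection of $(p_1,q_1)$ onto this real plane determines $\bar q_1-\tau p_1$, and has squared norm
$$|\bar q_1-\tau p_1|^2/(1+\tau^2).$$
For $DW$ the pairs are $(w,-\tau\bar w)$, and the corresponding quantity is $p_1-\tau\bar q_1$. If $i=j$, both projections record $\operatorname{Im}\xi_{ii}$.

Thus the first part of (9) gives the hypotheses of Lemma 6 for every $i\le j$. By the second part, the associated quantities $\mathcal E_{ij}$ satisfy
$$\sum_{i\le j}\mathcal E_{ij}\le C\int|\Pi_t\xi|^2\le C\int\operatorname{Re}\langle\xi,\eta\rangle .$$

Finally, $\langle\xi,\eta\rangle$ is the sum of $p_1p_2+q_1q_2$ over $i\le j$, with weight $\frac12$ when $i=j$. The multiplier $m$ is the same for all pairs, so summing Lemma 6 gives
$$\Big|\int\operatorname{Im}\langle\xi,\eta\rangle-\int m\operatorname{Re}\langle\xi,\eta\rangle\Big|\le C\theta^{-1/2}\int\operatorname{Re}\langle\xi,\eta\rangle .$$
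Since $m$ is bounded and $\operatorname{Re}\langle\xi,\eta\rangle\ge0$ pointwise, (7) follows. ∎

## 5. Analytic continuation for Hermitian matrix fields

**Proposition 8.** *Let $A,B:\mathbb R^n\to\mathbb M$ be measurable and Hermitian-valued. Let $\Lambda$ be invertible and let $\Gamma,a,b>0$. Suppose that for all $x,y$,*
$$\|A(x)B(y)\|_1\le\Gamma,\qquad|A(x)\Lambda|\le a,\qquad|\Lambda^{-1}B(y)|\le b.$$
*Then, for $\theta\in(0,1/2]$ and $|z-\frac12|\le c\sqrt\theta$,*
$$\big|\mathbb E\operatorname{tr}\big(P_zA(G)\,B(G)\big)\big|\le C\,\Gamma^{1-\theta}(ab)^\theta .$$

*Proof.* Rescaling $B$ and then $\Lambda$, we may assume that $\Gamma=a=1$. The seminorm $\|X\|=\sup_y\|XB(y)\|_1$ is left-invariant, and $\|A(x)\|\le1$.

There is a function $\varphi$ as in Section 4 such that
$$\varphi(X)\ge\tfrac14\|X\|^2\quad\text{for all }X,\qquad\varphi(A(x))\le1\quad\text{for all }x.$$
To construct it, start with the Moreau envelope
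$$X\mapsto\inf_Y\Big\{\tfrac12\|Y\|^2+\tfrac1{2\delta}|X-Y|^2\Big\}.$$
This function is convex and left-invariant, and has a Lipschitz gradient. For small $\delta$ it lies between $\frac14\|X\|^2$ and $\frac12\|X\|^2$. Convolve it with a smooth radial probability density of small support, and add a small positive multiple of $|X|^2$. Both operations increase the function, and the increase is arbitrarily small on the bounded range of $A$.

Define $\Phi$ by (5). Testing with a constant function and using $A(x)^*=A(x)$ gives
$$\Phi(A(x))\le1.\tag{10}$$

Next let $w$ be outer with $|w|=1/b$ on $J$ and $|w|=1$ elsewhere, so that $|w(0)|=b^{-\theta}$. For every $X\in\mathbb M$,
$$|\operatorname{tr}(XB(y))|\le\min\{\|X\|,\ \|X^*\|,\ b|X\Lambda|\}.$$
The middle bound uses $B(y)^*=B(y)$. Hence $|w(t)\operatorname{tr}(XB(y))|\le2\varphi_t(X)^{1/2}$ for a.e. $t$. Apply this to $X=F_T(t)$ and use the mean value property and the Cauchy–Schwarz inequality. We obtain
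$$|\operatorname{tr}(TB(y))|\le2b^\theta\,\Phi(T)^{1/2}\qquad(T\in\mathbb M).\tag{11}$$

It remains to control $\mathbb E\Phi(P_zA)$. Write $z=e^{-\zeta}$, using the principal logarithm. If $c$ is small enough, then $\operatorname{Re}\zeta\ge C_0\theta^{-1/2}|\operatorname{Im}\zeta|$. So multiplication by $\zeta$ maps $\Sigma_\theta$ into the closed right half-plane.

Let $f$ be an $\mathbb M$-valued polynomial, and put $f_s=P_{e^{-s\zeta}}f$. Then $\partial_sf_s=-\zeta\mathcal Nf_s$, where $\mathcal N=\sum_k(x_k\partial_k-\partial_k^2)$. Gaussian integration by parts gives
$$\frac d{ds}\mathbb E\Phi(f_s(G))=-\sum_k\mathbb E\operatorname{Re}\Big(\zeta\,\big\langle\partial_kf_s,\ \partial_k(\nabla\Phi\circ f_s)\big\rangle(G)\Big).$$
This is legitimate because $\nabla\Phi$ is Lipschitz. By Proposition 7, applied to difference quotients, each inner product lies in $\Sigma_\theta$ almost everywhere. So the derivative is nonpositive, and
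$$\mathbb E\Phi(P_zf(G))\le\mathbb E\Phi(f(G)).$$
Both sides are continuous in $f\in L^2$, so the inequality also holds for $f=A$. Together with (10) and (11), it gives
$$\big|\mathbb E\operatorname{tr}(P_zA(G)B(G))\big|\le2b^\theta\big(\mathbb E\Phi(P_zA(G))\big)^{1/2}\le2b^\theta.\qquad∎$$

## 6. Proofs of the main results

### Proof of Theorem 2

Put $h_0(x)=\mathbb Eh(x+G/2)$ and $g_0(y)=\mathbb Eg(y+G/2)$. Their Hessians are the real symmetric matrices
$$A(x)=2\,\mathbb E\big[G\,\nabla h(x+G/2)^T\big],\qquad B(y)=2\,\mathbb E\big[\nabla g(y+G/2)\,G^T\big].$$
By Bessel's inequality,
$$|A(x)\Lambda|\le2,\qquad|\Lambda^{-1}B(y)|\le2e^L.\tag{12}$$

**Step 1: a trace norm bound.** Fix $x,y$ and an orthogonal matrix $U$. Put $w(\cdot)=\nabla h(x+\cdot/2)$ and $v(\cdot)=\nabla g(y+U\cdot/2)$. The function
$$\chi(z)=\mathbb E\big[P_zw(G)\cdot v(G)\big]$$
is holomorphic in the unit disc. It is bounded there by $\|\Lambda^Tw\|_{L^2}\|\Lambda^{-1}v\|_{L^2}\le e^L$. For real $z$ it is an average of numbers $\nabla h(x')\cdot\nabla g(y')$, so $|\chi(z)|\le1$. Also
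$$\chi'(0)=\tfrac14\operatorname{tr}(A(x)B(y)U).$$
Applying Lemma 4 and maximizing over $U$, we obtain
$$\|A(x)B(y)\|_1\le CL\qquad\text{for all }x,y.\tag{13}$$

**Step 2: a wider domain of analyticity.** For real $|t|<3/4$, let $X,Y$ be jointly Gaussian and centred, each with covariance $\frac34I$, and with $\mathbb E[XY^T]=tI$. Put
$$\psi(t)=\mathbb E\big[\nabla h_0(X)\cdot\nabla g_0(Y)\big].$$
Then $|\psi(t)|\le1$. The Hermite expansion extends $\psi$ holomorphically to the disc $|t|<3/4$. For real $t$, Gaussian integration by parts gives $\psi'(t)=\mathbb E\operatorname{tr}(A(X)B(Y))$. In particular,
$$\psi'(0)=\operatorname{tr}\big(\mathbb E[\nabla h(G)G^T]\;\mathbb E[\nabla g(G)G^T]\big).\tag{14}$$

For real $|t|<1/4$ we can realize the pair as
$$X=\tfrac12G_0+\tfrac1{\sqrt2}G_1,\qquad Y=-\tfrac12G_0+\tfrac1{\sqrt2}G_2.$$
Here $G_1,G_2$ are standard Gaussian vectors with correlation $\frac12+2t$, and $G_0$ is an independent standard Gaussian vector. Write $A_{G_0}(x)=A(G_0/2+x/\sqrt2)$ and $B_{G_0}(y)=B(-G_0/2+y/\sqrt2)$. Then
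$$\psi'(t)=\mathbb E_{G_0}\mathbb E_G\operatorname{tr}\big(P_{1/2+2t}A_{G_0}(G)\,B_{G_0}(G)\big).$$
Both sides are holomorphic for $|t|<1/4$, so the identity holds on that whole disc.

For each value of $G_0$, apply Proposition 8 with the bounds (12) and (13). This gives
$$|\psi'(t)|\le CLe^{\theta L}\qquad\text{for complex }|t|\le c\sqrt\theta.$$
Choose $\theta=(\log L)/L$, which is less than $1/2$. Then $|\psi|\le CL^2$ on this disc, while $|\psi|\le1$ on its real diameter. Lemma 4 yields
$$|\psi'(0)|\le\frac{C\log L}{\sqrt\theta}=C\sqrt{L\log L}.$$
By (14), this proves Theorem 2. ∎

### Proof of Theorem 1

Let $h=\|\cdot\|_K$ and $g=\|\cdot\|_{K^\circ}$. Then $\nabla h\in K^\circ$ and $\nabla g\in K$. Since $K=-K$, we have the two-sided bound $|\nabla h(x)\cdot\nabla g(y)|\le1$.

Choose $\Lambda$ with $\Lambda B_2^n\subset K\subset d_K\Lambda B_2^n$. Then $|\Lambda^T\nabla h|\le1$ and $|\Lambda^{-1}\nabla g|\le d_K$, so Theorem 2 applies.

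In the $\ell$-position, the function $s\mapsto\mathbb Eh(e^{sW}G)$ is minimal at $s=0$ for every real traceless $W$. Hence $\mathbb E[\nabla h(G)G^T]$ is a multiple of the identity. By Euler's identity for homogeneous functions,
$$\mathbb E[\nabla h(G)G^T]=\frac{\mathbb Eh(G)}n\,I,\qquad\operatorname{tr}\mathbb E[\nabla g(G)G^T]=\mathbb Eg(G).$$
Theorem 2 therefore gives
$$\frac{(\mathbb E|G|)^2}{n}\,M(K)M^*(K)=\frac{\mathbb Eh(G)\,\mathbb Eg(G)}n\le C\sqrt{L\log L}.$$
Finally, $(\mathbb E|G|)^2\ge2n/\pi$, and $d_K\le\sqrt n$ by John's theorem. ∎

### Proof of Corollary 3

For the upper bound, put $K$ in $\ell$-position and dilate it so that $M(K)=M^*(K)$. The Sudakov and dual Sudakov inequalities (see [AGM]) state that
$$\log N(K,tB_2^n)\le CnM^*(K)^2/t^2,\qquad\log N(B_2^n,tK)\le CnM(K)^2/t^2.$$
Apply them to $K$ and $K^\circ$, and use Theorem 1.

For the lower bound, suppose that $E$ and $\lambda\ge1$ work for $K=[-1,1]^n$. Write $E=TB_2^n$, where $T$ is lower triangular with diagonal entries $\sigma_i>0$.

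Taking $t=\sqrt\lambda$ and comparing volumes gives
$$\Big(\prod_i\sigma_i\Big)^{1/n}\ge r:=c\sqrt{n/\lambda}.$$
Taking $t=2\sqrt{\lambda n}$ gives $N(E,tK)=1$. Hence $E\subset tK$, and $\sigma_i\le C\lambda r$ for all $i$.

It follows that $\sigma_i\ge r/e$ for at least $n/\log(C\lambda)$ indices $i$. The corresponding columns of $T$ lie in $E$ and are pairwise at $\ell_\infty$ distance at least $r/e$. Therefore
$$\log\frac n{\log(C\lambda)}\le\log N\big(E,\tfrac r6K\big)\le\frac{36\lambda n}{r^2}\le C\lambda^2,$$
and so $\lambda\ge c\sqrt{\log n}$. ∎
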